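\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\Dom}{\mathcal{D}}
\newcommand{\tr}{\operatorname{tr}}

\title{\normalsize\bf Algebraic Kleinian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Garsia proved that every compact Riemann surface is conformally equivalent to a real algebraic surface in Euclidean space. We solve the corresponding problem for closed aspherical Kleinian manifolds of every dimension $n\geq3$. Such a manifold is conformally equivalent to an algebraic submanifold of some $\R^N$ exactly when it is either flat, or hyperbolic with holonomy that is integral over a totally real field and whose Galois conjugates are all compact or orthochronous Lorentzian. The main step shows that Cartan's conformal connection, continued to the complexification of the manifold, is a rigid variation of Hodge structure.

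In each dimension some closed hyperbolic manifolds are conformally algebraic and others are not. The Weeks manifold is not, certain non-arithmetic manifolds are, and bending destroys the property.
\end{abstract}

\section{Introduction}

Nash showed that a closed smooth manifold is diffeomorphic to a component of a real algebraic set, \cite{Nash52}, and that every Riemannian metric on it is induced by a smooth embedding in Euclidean space, \cite{Nash56}. See \cite{Gromov} for a survey of the developments that followed. The two theorems cannot be combined in general, because an algebraic submanifold inherits an analytic metric. In conformal geometry, however, there is a classical positive result. Klein had asked whether every compact Riemann surface is conformally equivalent to a surface in $\R^3$. Garsia proved this in \cite{Garsia61}, and in \cite{Garsia62} he showed that the surface can be taken to be algebraic.

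Let us call a closed connected conformal manifold \emph{algebraic} if it is conformally diffeomorphic to a connected component of a nonsingular real algebraic set in some $\R^N$. In dimensions $n\geq3$ a general conformal structure already fails to be algebraic for local reasons. The counterparts of Riemann surfaces are the conformally flat manifolds, for which only global obstructions can occur. The surfaces of positive genus correspond to the \emph{aspherical Kleinian manifolds}. These are the closed manifolds $\Omega/\Gamma$, where $\Omega\subset S^n$ is a contractible domain and $\Gamma$ is a group of M\"obius transformations acting freely and properly discontinuously on $\Omega$. They include all closed flat and hyperbolic manifolds, and the quasi-Fuchsian deformations of the latter.

Our subject is Garsia's problem for this class: which aspherical Kleinian manifolds are algebraic? We have not found the question treated in the literature for $n\geq 3$, even for hyperbolic manifolds. The answer is arithmetic.

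\begin{definition}\label{def:adm}
A group $\Gamma\subset O^+(n,1)=\operatorname{Isom}(\HH^n)$ is \emph{admissible} if there are a totally real number field $K\subset\R$, a quadratic space $(V_0,f)$ over $K$ and an isometry $V_0\otimes_K\R\cong\R^{n,1}$ such that
\begin{itemize}
\item[(A1)] $\Gamma$ preserves an $\OK$-lattice $L_0\subset V_0$;
\item[(A2)] for every embedding $\tau:K\to\R$ the form $f^\tau$ has signature $(n+1,0)$ or $(n,1)$, and in the second case $\Gamma$ preserves each of the two cones of $f^\tau$-timelike vectors.
\end{itemize}
\end{definition}

Any number of places may be Lorentzian, so an admissible lattice need not be arithmetic. We prove the following (see Theorem \ref{thm:main}).

\begin{theorem*}
An aspherical Kleinian manifold of dimension $n\geq3$ is algebraic if and only if it is conformally equivalent to a flat manifold, or to a hyperbolic manifold $\HH^n/\Gamma$ with $\Gamma$ admissible.
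\end{theorem*}

The obstruction arises as follows. A conformally flat manifold $M$ carries Cartan's flat connection, which is locally the pull-back of the Maurer--Cartan form of the M\"obius group. The developing map may be transcendental, but the connection is a rational function of the $2$-jet of the metric. If $M$ is algebraic, the connection therefore extends to a complex quasi-projective variety $X$ whose real points include $M$. The extension has a harmonic metric, with Higgs field $\theta$. At a real point $x$, the space $\theta(T_xM)$ is an abelian subalgebra of the \emph{real} Lie algebra $\so(n+1,1)$, and the topology of $M$ forces it to have dimension $n$ somewhere. It must then be an algebra of translations.

From here on the argument is driven by the prolongations of the conformal algebra,
\begin{equation}\label{eq:liouville}
\mathfrak{co}(n)^{(1)}\cong\C^n,\qquad \mathfrak{co}(n)^{(2)}=0\qquad(n\geq3),
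\end{equation}
that is, by the infinitesimal form of Liouville's theorem. One application of (\ref{eq:liouville}) shows that the flat bundle is a variation of Hodge structure with Hodge numbers $(1,n,1)$. The bundle then has two real structures, one from $M$ and one from Hodge theory. Their product is a reflection commuting with $\Gamma$, so $M$ is hyperbolic. A second application shows that the bundle is cohomologically rigid, and this leads to (A1) and (A2). For the converse we map $M$ into the real locus of an orthogonal Shimura variety.

Several ingredients have well-known antecedents. Abelian subalgebras were used to control harmonic maps from K\"ahler manifolds by Sampson, \cite{Sampson}, and by Carlson and Toledo, \cite{CT}. The principle that rigid local systems and their Galois conjugates carry Hodge structures is Simpson's, \cite{Simpson92}. Our vanishing theorem is a relative of that of Calabi and Vesentini, \cite{CV}, and of Zuo's rigidity theorem, \cite{Zuo}. Real loci of arithmetic quotients were studied by Shimura, \cite{Shimura}, and their hyperbolic geometry by Allcock, Carlson and Toledo, \cite{ACT}. The closest result in spirit that we know is due to Bader, Fisher, Miller and Stover, \cite{BFMS}, who obtain arithmetic restrictions on the real hyperbolic manifolds that lie totally geodesically in complex hyperbolic manifolds of finite volume. There the ambient locally symmetric space is given. Here the Hodge structure has to be produced from the conformal class.

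We proceed in four sections. Section \ref{sec:two} works through one positive and one negative example. Section \ref{sec:background} sets up the algebraic framework and states the results from Hodge theory on which we rely. Section \ref{sec:core} contains the proof of the theorem. Section \ref{sec:examples} applies it to reflection groups, to manifolds with short geodesics and to bending.

\section{Two hyperbolic manifolds}\label{sec:two}

Before developing the theory we look at two cases that show where the arithmetic comes from.

\begin{example}\label{ex:sqrt2}
Over $K=\Q(\sqrt2)$ consider the forms
\[
f=x_1^2+\dots+x_n^2-\sqrt2\,x_0^2,\qquad q=f-\sqrt2\,y^2 .
\]
They have signatures $(n,1)$ and $(n,2)$, and their conjugates are positive definite. Let $e$ be a real vector on the $y$-axis with $q(e,e)=-1$, and let $\iota$ be the reflection $y\mapsto-y$. The map $x\mapsto[e+ix]$ embeds a sheet $\HH^n$ of the hyperboloid $f=-1$ in a component $\Dom$ of
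\[
\{[v]\in\C\mathbb{P}^{n+1}~|~q(v,v)=0,\ q(v,\bar v)<0\},
\]
as the fixed set of the antiholomorphic involution $[v]\mapsto[\iota\bar v]$. The quadratic differential $q(dv,dv)$ is well defined on $\Dom$ up to a factor, and its restriction to $\HH^n$ is $-f(dx,dx)$.

Let $\Lambda$ be a torsion-free normal subgroup of finite index in $O(q,\Z[\sqrt2])$ that preserves $\Dom$, and let $\Gamma\subset\Lambda$ be the stabilizer of $e$. Then $\Lambda\backslash\Dom$ is a projective variety with a real structure, and the closed manifold $\HH^n/\Gamma$ finitely covers a component of its real locus. The line spanned by $q(dv,dv)$ varies holomorphically on a projective variety, hence algebraically. So the conformal class of $\HH^n/\Gamma$ is given by algebraic functions. Lemma \ref{lem:embed} will turn this into a conformal embedding.
\end{example}

\begin{example}\label{ex:weeks}
The Weeks manifold $\HH^3/\Gamma$, with $\Gamma\subset PSL(2,\C)$, is also arithmetic. Its invariant trace field $k=\Q(\tr A^2~|~A\in\Gamma)$ is the non-real cubic field of discriminant $-23$, \cite{MR}. Choose $A\in\Gamma$ with $t=\tr A^2$ irrational. The conjugates of $t$ are $t$, $\bar t$ and a real number $t_0$. If we identify $\R^{3,1}$ with the Hermitian $2\times2$ matrices, the trace of $A^2$ on $\R^{3,1}$ is
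\[
t\bar t=N_{k/\Q}(t)/t_0 .
\]
This number generates a field isomorphic to $k$, so it has a non-real conjugate. All traces in an admissible group are totally real. By Theorem \ref{thm:main}, the Weeks manifold is not conformally equivalent to an algebraic submanifold of any $\R^N$. The same holds for each of its finite covers, since they have the same invariant trace field.
\end{example}

\section{Nash metrics and harmonic bundles}\label{sec:background}

This section prepares the three kinds of objects that enter the proof: algebraic metrics, the M\"obius Lie algebra, and harmonic metrics on flat bundles. Throughout, $n\geq3$ and $M$ is a closed connected $n$-manifold.

\subsection{Nash metrics}

A \emph{Nash manifold} is a smooth semialgebraic submanifold of a Euclidean space, and a map or tensor field is \emph{Nash} if it is smooth and semialgebraic. Our reference is \cite{BCR}. By the theorem of Artin and Mazur, \cite[Theorem 8.4.4]{BCR}, a compact connected Nash manifold is Nash diffeomorphic to a component of a nonsingular irreducible real algebraic set $Z\subset\R^k$, in such a way that finitely many given Nash functions become polynomials. In particular, a given Nash metric can be written as
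\begin{equation}\label{eq:poly}
g=\sum g_{ij}\,dx_i\,dx_j,\qquad g_{ij}\in\R[x_1,\dots,x_k].
\end{equation}
The following auxiliary lemma lets us forget the embedding. Its proof uses the twisting device of \cite{Nash54}.

\begin{lemma}\label{lem:embed}
A conformal manifold $M$ is algebraic if and only if it is conformally diffeomorphic to a Nash manifold with a Nash metric.
\end{lemma}

\begin{proof}
Only the sufficiency needs proof. Let $M\subset Z$ and $g$ be as in (\ref{eq:poly}), scaled so that $M\subset(-1,1)^k$. Choose a polynomial $p$ with $0<p<1$ on $M$ and $p<0$ on the rest of $Z\cap[-1,1]^k$. In the torus $T=(S^1)^{k+1}\subset\R^{2k+2}$, with angles $\phi_0,\dots,\phi_k$, define $W$ by
\[
x=(\cos\phi_1,\dots,\cos\phi_k)\in Z,\qquad \cos^2\phi_0=p(x).
\]
This is a nonsingular algebraic set consisting of disjoint copies of $M$. The pull-back of $g$ to $W$ is the restriction of a tensor $G=\sum G_{ij}d\phi_id\phi_j$ whose coefficients are trigonometric polynomials. Let $Q_l$ generate the ideal of $W$, and put $g_0=\sum d\phi_j^2$. After adding a large multiple of $\sum dQ_l^2$, and then a large multiple of $(\sum Q_l^2)g_0$, we may assume that $G>2\varepsilon g_0$ on all of $T$ for some $\varepsilon>0$.

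Let $\mathcal C$ be the cone of finite sums $\sum db^2$, where the $b$ are real trigonometric polynomials. For $\psi=m\cdot\phi$ with $m\in\Z^{k+1}$ we have $d\psi^2=(d\cos\psi)^2+(d\sin\psi)^2\in\mathcal C$. We claim that for each trigonometric polynomial $a$,
\begin{equation}\label{eq:unit}
Cg_0-da^2\in\mathcal C\quad\text{for all large constants }C .
\end{equation}
This holds for $a=\cos\psi$ and $a=\sin\psi$, because the sum of $d\psi^2$ over all changes of sign of the entries of $m$ is $2^{k+1}\sum m_j^2d\phi_j^2$. It passes to linear combinations because $2da^2+2db^2-d(a+b)^2=d(a-b)^2$.

The values of $G-2\varepsilon g_0$ form a compact set of positive definite matrices, so they lie in the interior of the cone spanned by finitely many $(m\cdot d\phi)^2$. A partition of unity gives $G-2\varepsilon g_0=\sum c_m(m\cdot d\phi)^2$ with continuous $c_m>0$. Approximate the $c_m$, and correct the error with a linear right inverse of $(c_m)\mapsto\sum c_m(m\cdot d\phi)^2$. In this way the $c_m$ become strictly positive trigonometric polynomials, and these are sums of squares, \cite{Schmudgen}. Thus $G-2\varepsilon g_0=\sum a_l^2d\psi_l^2$. For an integer $r>0$,
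\[
G-\varepsilon g_0=\sum_l\Bigl(d\bigl(\tfrac{a_l}{r}\cos r\psi_l\bigr)^2+d\bigl(\tfrac{a_l}{r}\sin r\psi_l\bigr)^2\Bigr)+\Bigl(\varepsilon g_0-\frac1{r^2}\sum_l da_l^2\Bigr).
\]
By (\ref{eq:unit}) this belongs to $\mathcal C$ when $r$ is large, say $G=\varepsilon g_0+\sum db_j^2$. The map $y\mapsto(\sqrt\varepsilon\,y,b_1(y),b_2(y),\dots)$ is an isometric embedding of $(T,G)$. It takes $W$ to the graph of a polynomial map over $\sqrt\varepsilon\,W$, which is a nonsingular algebraic set.
\end{proof}

Now let $g$ be a conformally flat Nash metric, written as in (\ref{eq:poly}). Remove from the complexification of $Z$ its singular points and the points where $g$ degenerates. We obtain a smooth connected quasi-projective variety $X$ of complex dimension $n$. Complex conjugation $\sigma$ acts on $X$, and $M$ is a component of its fixed set.

Let $\nabla^g$ and $P$ be the Levi-Civita connection and the Schouten endomorphism of the holomorphic metric $g$ on $X$. On $V=\C\oplus TX\oplus\C$, Cartan's connection takes the form, \cite{BEG},
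\begin{equation}\label{eq:tractor}
D_v(s,\mu,r)=\bigl(ds(v)-g(v,\mu),\ \nabla^g_v\mu+rv+sPv,\ dr(v)-g(Pv,\mu)\bigr).
\end{equation}
It preserves the quadratic form $q=2sr+g(\mu,\mu)$. Over $M$ it is flat, and its monodromy is the holonomy $\pi_1(M)\to O^+(n+1,1)$ of the conformal structure. Since $M$ is Zariski dense, $D$ is flat on $X$. Since (\ref{eq:tractor}) has real coefficients, $\sigma$ lifts to an antilinear involution $\kappa$ of $V$ that preserves $D$ and conjugates $q$. Over $M$ the fixed bundle $V^\kappa$ has signature $(n+1,1)$.

\subsection{The M\"obius algebra}

We write elements of an orthogonal Lie algebra as bivectors, $(a\wedge b)x=q(b,x)a-q(a,x)b$. For an isotropic line $\ell$, the subalgebra $\ell\wedge\ell^\perp$ consists of the translations of the sphere that fix the point $\ell$.

\begin{lemma}\label{lem:abelian}
Let $\mathfrak a\subset\so(m,1)$ be a real abelian subalgebra of dimension $n$, where $m\leq n+1$. Then $m=n+1$ and $\mathfrak a=\ell\wedge\ell^\perp$ for a real isotropic line $\ell$.
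\end{lemma}

\begin{proof}
The connected abelian group generated by $\mathfrak a$ fixes a point of $\HH^m$ or of its boundary. In the first case $\dim\mathfrak a\leq\lfloor m/2\rfloor<n$. So $\mathfrak a$ acts on $\R^{m-1}$ by infinitesimal similarities. If some element has a non-zero dilation part, then it has a unique zero, at which all of $\mathfrak a$ vanishes. This gives $\dim\mathfrak a\leq1+\lfloor(m-1)/2\rfloor<n$. Hence $\mathfrak a$ consists of Euclidean motions. Let $k$ be the dimension of its space of pure translations. The linear parts of $\mathfrak a$ commute and annihilate this space, so
\[
n\leq k+\lfloor(m-1-k)/2\rfloor .
\]
This forces $k=m-1=n$.
\end{proof}

Let $Y\in\g=\so(n+2,\C)$ be semisimple with eigenvalues $1,0,-1$ of multiplicities $1,n,1$, and let $\g=\g_{-1}\oplus\g_0\oplus\g_1$ be the eigenspace decomposition of $\operatorname{ad}Y$. Then $\g_{-1}=\ell\wedge\ell^\perp$, where $\ell=\ker(Y+1)$. We can identify $\g_0$ with $\mathfrak{co}(n,\C)$, and $\g_{\pm1}$ with $\C^n$, so that
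\begin{equation}\label{eq:bracket}
[[z,v],x]=\langle z,v\rangle x+\langle z,x\rangle v-\langle v,x\rangle z,\qquad z\in\g_1,\ v,x\in\g_{-1}.
\end{equation}
We shall use the classical facts (\ref{eq:liouville}) in the following form.

\begin{lemma}\label{lem:prolong}
\textup{(i)} If a linear map $A:\g_{-1}\to\g_0$ satisfies $[Av,w]=[Aw,v]$, then $A=[z,\cdot\,]$ for a unique $z\in\g_1$.

\textup{(ii)} If a linear map $B:\g_{-1}\to\g_1$ satisfies $[Bv,w]=[Bw,v]$, then $B=0$.
\end{lemma}

\begin{proof}
By (\ref{eq:bracket}) there is a unique $z$ such that $A'=A-[z,\cdot\,]$ takes values in $\so(n,\C)$. The tensor $\langle(A'u)v,w\rangle$ is symmetric in $u,v$ and skew in $v,w$, so it vanishes. This proves (i).

In (ii), the scalar parts of the equation show that $B$ is symmetric. The skew parts give
\[
\langle Bv,x\rangle w-\langle w,x\rangle Bv=\langle Bw,x\rangle v-\langle v,x\rangle Bw .
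\]
Summing over $w=x$ in an orthonormal basis we get $(2-n)B=(\tr B)\operatorname{id}$. Taking traces gives $\tr B=0$, and hence $B=0$.
\end{proof}

\subsection{Harmonic metrics}\label{sec:harmonic}

Let $X$ be a smooth connected quasi-projective variety. We write $X=\bar X\setminus\Delta$, with $\bar X$ smooth and projective and $\Delta=\bigcup\Delta_i$ a simple normal crossing divisor. When $X$ has a real structure $\sigma$, we choose $\bar X$ so that $\sigma$ extends to it.

A Hermitian metric $h$ on a flat bundle $(V,D)$ gives a splitting $D=\nabla+\Psi$, with $\nabla$ unitary and $\Psi$ self-adjoint. Decompose into types: $\nabla=\partial+\bar\partial$ and $\Psi=\theta+\theta^\dagger$. The metric is \emph{pluriharmonic} if $(\bar\partial+\theta)^2=0$. In that case $E=(V,\bar\partial)$ is a holomorphic bundle,
\begin{equation}\label{eq:higgs}
\bar\partial\theta=0,\qquad\partial\theta=0,\qquad[\theta(v),\theta(w)]=0,
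\end{equation}
and $D_t=\nabla+t\theta+\bar t\theta^\dagger$ is flat for all $|t|=1$. The metric is \emph{tame} if the characteristic polynomial of $\theta$ has logarithmic poles along $\Delta$, and \emph{pure imaginary} if moreover the residues of $\theta$ have purely imaginary eigenvalues.

We quote four results. The first is due to Corlette, \cite{Corlette}, Jost and Zuo, \cite{JZ}, and in this form to Mochizuki, \cite{Moc07}.

\begin{theorem}\label{thm:CJZ}
An irreducible flat bundle on $X$ has a tame pure imaginary pluriharmonic metric, unique up to a constant factor.
\end{theorem}

The second is Mochizuki's Kobayashi--Hitchin correspondence, \cite[Theorems 1.4 and 1.7]{Moc06}, together with Simpson's description of the local monodromy, \cite{Simpson90}. Stability and characteristic numbers refer to a fixed ample class on $\bar X$.

\begin{theorem}\label{thm:KH}
\textup{(i)} A tame pluriharmonic metric on an irreducible flat bundle prolongs $(E,\theta)$, by growth of norms, to a stable parabolic Higgs bundle $(E_*,\theta)$ on $(\bar X,\Delta)$ whose parabolic degree and parabolic $\mathrm{ch}_2$-number vanish. Prolongation is compatible with duals and orthogonal sums.

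\textup{(ii)} A stable parabolic Higgs bundle whose parabolic first Chern class vanishes has parabolic $\mathrm{ch}_2$-number $\leq0$. If equality holds, it is the prolongation for a tame pluriharmonic metric, which is unique up to a constant factor.

\textup{(iii)} With suitable sign conventions, the eigenvalues of the monodromy around $\Delta_i$ are the numbers $\exp(-2\pi ib+4\pi\operatorname{Im}a)$, where $b$ is a parabolic weight along $\Delta_i$ and $a$ is an eigenvalue of the residue of $\theta$ on the corresponding graded piece.
\end{theorem}

The third belongs to Saito's theory, \cite{Saito}, taken with real coefficients. We call a flat bundle \emph{quasi-unipotent} if the eigenvalues of its monodromies around the $\Delta_i$ are roots of unity.

\begin{theorem}\label{thm:Saito}
Let $\mathcal V$ be a quasi-unipotent polarized real variation of Hodge structure of weight $0$ on $X$. Then $H^1(X,\mathcal V)$ has a real mixed Hodge structure with weights $\geq1$. Every class in $F^1H^1$ comes from the hypercohomology of the subcomplex
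\[
F^1\mathcal V\to\Omega^1\otimes F^0\mathcal V\to\Omega^2\otimes F^{-1}\mathcal V\to\cdots
\]
of the holomorphic de Rham complex on $X$.
\end{theorem}

The last is a case of the theorem of Klevdal and Patrikis, \cite[Theorem 1.2]{KP}, which extends that of Esnault and Groechenig, \cite{EG}. Their rigidity hypothesis is the vanishing of a subspace of the group $H^1$ below.

\begin{theorem}\label{thm:KP}
Let $\rho:\pi_1(X)\to SO(n+2,\C)$ be quasi-unipotent with Zariski dense image, and suppose that $H^1(X,\operatorname{Ad}\rho)=0$. Then all eigenvalues of all $\rho(\gamma)$ are algebraic integers.
\end{theorem}

We apply these results to \emph{orthogonal} flat bundles, that is, to flat bundles with a parallel nondegenerate symmetric bilinear form $q$. Define an antilinear map $J$ by $h(x,y)=q(x,Jy)$. We call $h$ \emph{normalized} if $q:V\to V^*$ is an isometry, or equivalently if $J^2=1$. Then $q$ and $J$ are $\nabla$-parallel, and $\theta$ takes values in $\so(V)$. For $A\in\so(V)$ we have $A^\dagger=-JAJ$.

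If $V$ is irreducible, the metric of Theorem \ref{thm:CJZ} is proportional to its dual, so exactly one of its multiples is normalized. We call this multiple the \emph{canonical metric}. Being tame, pure imaginary and pluriharmonic is preserved by conjugating the bundle and by pulling back under $\sigma$. Hence an isomorphism of irreducible orthogonal flat bundles preserves canonical metrics, whether it is linear or antilinear and whether it covers the identity or $\sigma$.

\begin{definition}
Let $V$ be an orthogonal flat bundle with a normalized pluriharmonic metric. A \emph{grading} is a self-adjoint, $\nabla$-parallel section $Y$ of $\so(V)$ with $[Y,\theta]=-\theta$. It is \emph{dominant} if $\dim X=n$, the eigenvalues of $Y$ are $1,0,-1$ with multiplicities $1,n,1$, and $\theta:T_xX\to\g_{-1}$ is bijective for some $x$.
\end{definition}

Suppose that a grading $Y$ has integer eigenvalues, with eigenbundles $E^p$. Both $J$ and $(-1)^Y$ are $\nabla$-parallel and anticommute with $\Psi$. Therefore
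\begin{equation}\label{eq:c}
c=J\,(-1)^Y
\end{equation}
is a $D$-parallel antilinear involution. It conjugates $q$, it exchanges $E^p$ with $E^{-p}$, and $q(x,cx)=(-1)^ph(x,x)$ on $E^p$. With $F^p=\bigoplus_{r\geq p}E^r$, these data make $V$, and hence $\so(V)$, a polarized real variation of Hodge structure of weight $0$.

\begin{lemma}\label{lem:unique}
Let $V$ be irreducible, with its canonical metric and a grading $Y$. Let $s$ be an involution of the orthogonal flat bundle $V$ covering $\sigma$. Then $s$ commutes with $J$. If $s$ is antilinear then $sYs=Y$, and if $s$ is linear then $sYs=-Y$.
\end{lemma}

\begin{proof}
The difference of two gradings is $\nabla$-parallel and commutes with $\theta$ and $\theta^\dagger$. It is therefore a $D$-parallel section of $\so(V)$, and it vanishes by Schur's lemma. So gradings are unique.

The map $s$ preserves $h$, and hence $J$, $\nabla$ and $\Psi$. For a real tangent vector $v$ we have $\theta(v)=\frac12(\Psi(v)-i\Psi(iv))$. Since $\sigma$ is antiholomorphic,
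\begin{equation}\label{eq:stheta}
s\,\theta(v)\,s=\begin{cases}\theta(\sigma_*v)&\text{if $s$ is antilinear},\\ \theta(\sigma_*v)^\dagger&\text{if $s$ is linear}.\end{cases}
\end{equation}
So $sYs$ is a grading in the first case, and $-sYs$ is a grading in the second.
\end{proof}

\section{Algebraicity of conformal structures}\label{sec:core}

We first prove a rigidity theorem that does not involve real points. Sections \ref{sec:real} and \ref{sec:galois} then derive the obstructions to algebraicity, and Section \ref{sec:models} shows that there are no others.

\subsection{Rigidity of dominant gradings}

\begin{lemma}\label{lem:vanish}
Let $V$ be a quasi-unipotent orthogonal flat bundle on $X$ with a dominant grading. Then $H^1(X,\so(V))=0$.
\end{lemma}

\begin{proof}
Let $U\subset X$ be the set where $\theta:TX\to\g_{-1}$ is bijective. Its complement is a proper analytic subset. So $\pi_1(U)\to\pi_1(X)$ is onto, and the restriction map $H^1(X,\so(V))\to H^1(U,\so(V))$ is injective.

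Take $\mathcal V=\so(V)$ in Theorem \ref{thm:Saito}. The complex displayed there has a finite filtration with graded pieces
\[
\g_p\longrightarrow\Omega^1\otimes\g_{p-1}\longrightarrow\Omega^2\otimes\g_{p-2}\longrightarrow\cdots,\qquad p\geq1,
\]
in which the differential is the bracket with $\theta$. Over $U$ we identify $TX$ with $\g_{-1}$. Each piece is then exact in degrees $0$ and $1$. This is Lemma \ref{lem:prolong}(i) for $p=1$ and Lemma \ref{lem:prolong}(ii) for $p=2$, while for $p\geq3$ the terms in these degrees are zero. So the first hypercohomology of the complex over $U$ vanishes.

It follows that every class in $F^1H^1(X,\so(V))$ restricts to zero on $U$, and is therefore zero. A real mixed Hodge structure with $F^1=0$ has only Hodge types $(a,b)$ with $a,b\leq0$. Since the weights are $\geq1$, the whole group vanishes.
\end{proof}

The bundle (\ref{eq:tractor}) is not known in advance to be quasi-unipotent. To remove that hypothesis we perturb the parabolic weights, a technique used extensively in \cite{Moc06}.

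\begin{theorem}\label{thm:rigid}
Let $V$ be an irreducible orthogonal flat bundle on $X$ whose canonical metric has a dominant grading. Then $V$ is quasi-unipotent and $H^1(X,\so(V))=0$.
\end{theorem}

\begin{proof}
Let $(E_*,\theta)$ be the prolongation in Theorem \ref{thm:KH}(i). It is self-dual, so its set of weights along each $\Delta_i$ is invariant under $b\mapsto-b$ as well as under $b\mapsto b+1$. List the weights that lie in $(0,\frac12)$, for all $i$, as a vector $\alpha\in\R^N$. Because $\theta$ is nilpotent, Theorem \ref{thm:KH}(iii) and Lemma \ref{lem:vanish} reduce the theorem to showing that $\alpha$ is rational.

For $\beta$ near $\alpha$, define $E^\beta_*$ by keeping the sheaves of the filtration and moving the jumps from $\pm\alpha_j+\Z$ to $\pm\beta_j+\Z$. The form $q$ still identifies $(E^\beta_*,\theta)$ with its dual, so the parabolic first Chern class is zero. The bundle also still splits according to the eigenvalues of $Y$.

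The parabolic degree of a saturated subsheaf has the form $d+\sum a_j\beta_j$, where $d\in\frac12\Z$ and the $a_j$ are integers bounded independently of the subsheaf. At $\beta=\alpha$ the negative numbers of this form are bounded away from zero. Hence $(E^\beta_*,\theta)$ is stable for all $\beta$ near $\alpha$.

By its definition, the parabolic $\mathrm{ch}_2$-number of $E^\beta_*$ is a polynomial $p(\beta)$ of degree at most two with rational coefficients. Theorem \ref{thm:KH} gives $p(\alpha)=0$, and $p\leq0$ near $\alpha$. So $\alpha$ belongs to the set $\mathcal A$ of critical points of $p$. This is an affine subspace defined over $\Q$, and $p$ vanishes on it.

Let $\beta\in\mathcal A$ be near $\alpha$. Theorem \ref{thm:KH}(ii) gives a pluriharmonic metric $h_\beta$ for the same Higgs bundle $(E,\theta)$ on $X$, with prolongation $E^\beta_*$. By uniqueness it can be normalized. For $|t|=1$, the automorphism $t^Y$ of $E^\beta_*$ has determinant one and multiplies $\theta$ by $t^{-1}$. By uniqueness again, it preserves $h_\beta$. Thus $Y$ is self-adjoint for $h_\beta$, and since it is holomorphic it is parallel. We obtain an orthogonal flat bundle $V_\beta$ with a dominant grading. The eigenvalues of its local monodromies, other than $\pm1$, are the numbers $e^{\pm2\pi i\beta_j}$.

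Suppose that $\dim\mathcal A>0$. The rational points of $\mathcal A$ near $\alpha$ then give infinitely many non-isomorphic quasi-unipotent bundles $V_\beta$. By Lemma \ref{lem:vanish} and Weil's criterion, \cite{Weil}, each of them defines an open conjugacy class in the algebraic variety $\operatorname{Hom}(\pi_1(X),O(n+2,\C))$. An open class is dense in some irreducible component, so there are only finitely many. This contradiction shows that $\mathcal A=\{\alpha\}$, and so $\alpha$ is rational.
\end{proof}

\subsection{Real points}\label{sec:real}

Let $M=\Omega/\Gamma$ be an aspherical Kleinian manifold. The group $\Gamma\cong\pi_1(M)$ is discrete and torsion-free, and $H_n(\Gamma,\Z/2)\neq0$. Consequently $\Gamma$ cannot act freely and properly on a contractible manifold of dimension less than $n$, and any such action in dimension $n$ is cocompact.

If $\Gamma$ is elementary, it is virtually abelian of rank $n$. It is then a cocompact group of Euclidean motions of $\R^n=S^n\setminus\{\infty\}$. The fixed point $\infty$ is not in $\Omega$, and $\Omega/\Gamma$ is compact and open in $\R^n/\Gamma$. So $M=\R^n/\Gamma$ is flat.

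In this subsection and the next we assume that $\Gamma$ is not elementary and that $M$ is algebraic. We let $X,\sigma,V,\kappa$ be the objects constructed around (\ref{eq:tractor}). Fix $x_0\in M$, and let $\rho$ be the monodromy representation of $\pi_1(X,x_0)$. Its image contains $\Gamma$.

\begin{lemma}\label{lem:dominant}
The flat bundle $V$ is irreducible, and its canonical metric has a dominant grading.
\end{lemma}

\begin{proof}
The smallest $\Gamma$-invariant totally geodesic subspace of $\HH^{n+1}$ has dimension $n$ or $n+1$. On it, the Zariski closure of $\Gamma$ contains the identity component of the isometry group, \cite{CG}. So either $\Gamma$ acts irreducibly on $V_{x_0}$, or its only non-zero proper invariant subspaces are a real spacelike line and the orthogonal complement of that line, both complexified. Put $W=V$ if $\rho$ is irreducible. Otherwise $\rho$ preserves both subspaces, and we let $W$ be the flat subbundle of rank $n+1$. In each case $W$ is an irreducible, $\kappa$-invariant orthogonal flat bundle. Over $M$ the real bundle $W^\kappa$ has signature $(m,1)$, with $m=n+1$ or $m=n$ respectively. We give $W$ its canonical metric.

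Over $M$, the map $J$ commutes with $\kappa$, and $q(\cdot,J\cdot)$ is positive definite on $W^\kappa$. So the $(-1)$-eigenspace of $J$ in $W^\kappa$ is a timelike line. This line defines a $\Gamma$-equivariant map $\Omega\to\HH^m$, and thus a map
\[
u:M\to\HH^m/\Gamma .
\]
Both spaces are aspherical, so $u$ is a homotopy equivalence. If its rank were everywhere less than $n$, it would pull back every $n$-form to zero. This is impossible, as one sees on the orientation cover. Hence $u$ is an immersion on a non-empty open set $M_0\subset M$.

Let $x\in M_0$. For $v\in T_xM$ we have $D_vJ=2\Psi(v)J$ and $\Psi(v)=\theta(v)+\theta(v)^\dagger$. Therefore $\theta$ is injective on $T_xM$. The computation (\ref{eq:stheta}) shows that $\theta(v)$ commutes with $\kappa$. By (\ref{eq:higgs}), $\theta(T_xM)$ is an $n$-dimensional abelian subalgebra of $\so(W^\kappa_x)\cong\so(m,1)$. Lemma \ref{lem:abelian} gives $m=n+1$, so $V=W$ is irreducible. Complexifying, it also gives
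\begin{equation}\label{eq:image}
\theta(T_xX)=\ell_x\wedge\ell_x^\perp
\end{equation}
for an isotropic line $\ell_x$.

Let $U\subset X$ be the set where $\theta$ is injective. It is the complement of a proper analytic subset, so it is connected. On $U$ the image of $\theta$ is a holomorphic section of the bundle of $n$-planes in $\so(E)$. The planes of the form $\ell\wedge\ell^\perp$ make up a closed complex submanifold of this bundle, isomorphic to the bundle of isotropic lines. A holomorphic function that vanishes on an open subset of $M$ vanishes near it in $X$. Hence (\ref{eq:image}) holds on all of $U$, and $\ell$ is a holomorphic line subbundle of $E|_U$.

The lines $\ell$ and $J\ell$ are $h$-orthogonal, because $\ell$ is isotropic. Define $Y$ on $U$ to be $-1$ on $\ell$, to be $1$ on $J\ell$, and to be $0$ on the orthogonal complement of these lines. Then $Y$ is a smooth self-adjoint section of $\so(V)$, and $[Y,\theta]=-\theta$. It remains to see that $Y$ is parallel.

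The conjugacy class of $Y$ is constant, so $\nabla Y$ takes values in $[\g,Y]=\g_{-1}\oplus\g_1$. If $s$ is a holomorphic section of $\ell$, then $Ys=-s$ gives $(\bar\partial Y)s=0$. The line $\ell$ is annihilated by $\g_{-1}$, but by no non-zero element of $\g_1$. So $\bar\partial Y$ takes values in $\g_{-1}$, and its adjoint $\partial Y$ takes values in $\g_1$. Applying $\partial$ to $[Y,\theta]=-\theta$ and using $\partial\theta=0$, we find
\[
[\partial_vY,\theta(w)]=[\partial_wY,\theta(v)] .
\]
By Lemma \ref{lem:prolong}(ii), $\partial Y=0$, and hence $\nabla Y=0$. In particular $Y$ is holomorphic and of constant norm on $U$. By Riemann's extension theorem it extends to $X$, and by continuity the extension is a dominant grading.
\end{proof}

We now have two flat real structures on $V$. The map $\kappa$ covers $\sigma$, while the map $c$ of (\ref{eq:c}) covers the identity. They commute by Lemma \ref{lem:unique}. Their product
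\[
\iota=\kappa c
\]
is a linear involution of the orthogonal flat bundle $V$, covering $\sigma$.

\begin{lemma}\label{lem:fuchsian}
At each point of $M$, the map $\iota$ is the reflection in a spacelike unit vector $e\in V^\kappa$. The group $\Gamma$ fixes $e$, and $\Omega$ is a round ball. Thus $M$ is conformally the hyperbolic manifold $\HH^n/\Gamma$ defined by the action of $\Gamma$ on $e^\perp\cap V^\kappa_{x_0}$.
\end{lemma}

\begin{proof}
At a point of $M$ the eigenspaces $E^1,E^0,E^{-1}$ of $Y$ are $\kappa$-invariant, and $\iota=J(-1)^Y$ on $V^\kappa$. The involution $J$ of $V^\kappa$ has exactly one negative eigenvalue. Since $J$ exchanges $E^1$ and $E^{-1}$, this eigenvalue occurs in the plane $(E^1\oplus E^{-1})^\kappa$, and $J=1$ on $(E^0)^\kappa$. So $\iota$ equals $1$ on $(E^0)^\kappa$ and $-J$ on the plane. It is the reflection in the $J$-fixed line of the plane, which is spacelike.

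Along $M$ the map $\iota$ is a parallel endomorphism, so it commutes with $\Gamma$. Hence $\Gamma$ preserves the hyperplane $\HH^n\subset\HH^{n+1}$ orthogonal to $e$, and it acts cocompactly there. Fixed points of non-trivial elements of $\Gamma$ are dense in the sphere $\partial\HH^n$, so $\Omega$ is disjoint from this sphere. It follows that $\Omega$ lies in one of the two complementary balls, $B$. Then $\Gamma$ preserves $B$, and so it fixes $e$. Finally $\Omega/\Gamma$ is compact and open in $B/\Gamma$, whence $\Omega=B$.
\end{proof}

\subsection{Galois conjugates}\label{sec:galois}

Choose a $q$-orthonormal basis of $V_{x_0}$ whose last vector is $e$. Then $\rho$ takes values in $O(n+2,\C)$, the reflection $\iota$ is $\operatorname{diag}(1,\dots,1,-1)$, and
\begin{equation}\label{eq:iota}
\iota\,\rho(\gamma)\,\iota=\rho(\sigma_*\gamma).
\end{equation}
Let $\Pi$ be the group generated by $\iota$ and the image of $\rho$. It is finitely generated, and it contains that image with index at most two. A field automorphism $\tau$ of $\C$, applied to matrix entries, gives a representation $\rho^\tau$ and a group $\Pi^\tau$. It fixes $e$ and $\iota$.

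\begin{lemma}\label{lem:integral}
The eigenvalues of all elements of $\Pi$ are algebraic integers.
\end{lemma}

\begin{proof}
The Zariski closure of the image of $\rho$ contains $SO(n+1,\C)$. This cannot be its identity component, for then the line $\C e$ would be $\rho$-invariant. Since $\so(n+1,\C)$ is a maximal subalgebra, the closure contains $SO(n+2,\C)$.

By Lemma \ref{lem:dominant} and Theorem \ref{thm:rigid}, $V$ is quasi-unipotent. Pull it back to the cover of $X$, of degree at most two, on which $\det\rho$ is trivial. The pull-back is quasi-unipotent and has a dominant grading, so Lemma \ref{lem:vanish} and Theorem \ref{thm:KP} apply to it. Every element of $\Pi$ has a power in its monodromy group.
\end{proof}

\begin{lemma}\label{lem:conj}
For each $\tau$, the real span $R_\tau$ of the orbit $\Pi^\tau e$ is a real form of $\C^{n+2}$ on which $q$ is real. On $R_\tau\cap e^\perp$, either $q$ is positive definite, or $-q$ has signature $(n,1)$ and $\Gamma^\tau$ preserves both timelike cones.
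\end{lemma}

\begin{proof}
Let $V^\tau$ be the flat bundle of $\rho^\tau$. Irreducibility, quasi-unipotence and the vanishing of $H^1(\pi_1(X),\operatorname{Ad}\rho)$ are invariant under $\tau$. So $V^\tau$ has all three properties. By (\ref{eq:iota}) it has a linear involution $\iota$ covering $\sigma$. Along $M$, the vector $e$ extends to a flat section, and $\iota$ is the reflection in this section.

Give $V^\tau$ its canonical metric $h$. We construct a grading by Simpson's argument, \cite{Simpson92}. If $\theta=0$, take $Y=0$. Suppose that $\theta\neq0$. The eigenvalues of the residues of $\theta$ are purely imaginary, and by Theorem \ref{thm:KH}(iii) they are real, so they vanish. Thus $h$ is also tame and pure imaginary for each of the orthogonal flat connections $D_t$. The conjugacy class of $\rho^\tau$ is open, so for $t$ near $1$ there is a gauge transformation $A_t$ that preserves $q$ and takes $D$ to $D_t$. By uniqueness of the canonical metric it preserves $h$. Therefore $A_t$ is $\nabla$-parallel and $A_t\theta A_t^{-1}=t\theta$.

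The $\nabla$-parallel automorphisms that preserve $q$ and $h$ and multiply $\theta$ by a constant of modulus one form a compact Lie group. We have shown that this group maps onto $S^1$. So its Lie algebra contains an element $iY$ with $[Y,\theta]=-\theta$, and $Y$ is a grading.

By Lemma \ref{lem:unique}, $\iota Y\iota=-Y$. Over $M$ this means that $Y=e\wedge w$ with $w\in e^\perp$. If $Y\neq0$, then $Y$ has rank two and $e$ lies in its image. Its non-zero eigenvalues are $\pm a$ for some $a>0$, and the eigenvalues of $\operatorname{ad}Y$ on $\so(V^\tau)$ are $0,\pm a$. Since $[Y,\theta]=-\theta$, we have $a=1$.

In both cases (\ref{eq:c}) defines a flat real structure $c$ that commutes with $\iota$, and hence with $\Pi^\tau$. It preserves the line $\C e$ and conjugates $q$, so $ce=\pm e$. The sign is that of $q(e,ce)$.

If $Y=0$, then $ce=e$. The orbit of $e$ spans $\C^{n+2}$, so $R_\tau=\{x~|~cx=x\}$, and $q=h$ is positive definite on this space.

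If $Y\neq0$, then $e\in E^1\oplus E^{-1}$, so $ce=-e$ and $R_\tau=\{x~|~cx=-x\}$. On this space $q$ is positive on the plane cut out by $E^1\oplus E^{-1}$, and negative on the $n$-dimensional space cut out by $E^0$. So $-q$ has signature $(n,1)$ on $R_\tau\cap e^\perp$. Finally, $iY$ commutes with $c$. Hence $iYe$ is a nowhere vanishing section over $M$ of the positive plane, orthogonal to $e$. It is a global timelike section of the flat bundle with fiber $(R_\tau\cap e^\perp,-q)$, so the monodromy $\Gamma^\tau$ preserves the two cones.
\end{proof}

\begin{theorem}\label{thm:necessary}
The lattice $\Gamma\subset O^+(n,1)$ of Lemma \ref{lem:fuchsian} is admissible.
\end{theorem}

\begin{proof}
For $\delta\in\Pi$ we have
\[
2q(\delta e,e)=\tr\delta-\tr(\iota\delta).
\]
These numbers are algebraic integers by Lemma \ref{lem:integral}, and they are totally real by Lemma \ref{lem:conj}. Let $K\subset\R$ be the field that they generate. Any two vectors of the orbit $\Pi e$ have scalar product in $\frac12\OK$.

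Choose a basis of $\C^{n+2}$ from this orbit, and let $V_K$ be its $K$-span. Then $V_K$ contains the orbit, so it is $\Pi$-invariant. The field $K$ is generated by the Gram matrix of the basis and the matrices of finitely many generators of $\Pi$. It is therefore a number field. The $\OK$-span $L$ of the orbit is contained in half the dual of the lattice spanned by the basis. So $L$ is a $\Pi$-invariant lattice.

Put $V_0=V_K\cap e^\perp$ and $L_0=L\cap V_0$. Every embedding $K\to\R$ extends to an automorphism $\tau$ of $\C$, and this identifies $V_0\otimes_\tau\R$ with $R_\tau\cap e^\perp$. Choose $\lambda\in K$ positive at the places where $q$ is definite on this space, and negative at the others. By Lemma \ref{lem:conj}, $f=\lambda q|_{V_0}$ satisfies (A2).

For $\tau=\operatorname{id}$ we have $c=\kappa$ on $e^\perp$, so $R_\tau\cap e^\perp=i\,(e^\perp\cap V^\kappa_{x_0})$. After rescaling, multiplication by $i$ is a $\Gamma$-equivariant isometry from the space $\R^{n,1}$ of Lemma \ref{lem:fuchsian} to $(V_0\otimes_K\R,f)$. This gives (A1).
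\end{proof}

\subsection{Algebraic models}\label{sec:models}

We now extend the construction of Example \ref{ex:sqrt2}. When there are several Lorentzian places, the real locus of the Shimura variety has dimension larger than $n$, and we have to approximate a map into it.

\begin{theorem}\label{thm:sufficient}
A closed hyperbolic manifold $M=\HH^n/\Gamma$ with $\Gamma$ admissible is algebraic.
\end{theorem}

\begin{proof}
Let $\tau_1=\operatorname{id},\tau_2,\dots,\tau_r$ be the Lorentzian places of $f$. Choose $d\in\OK$ negative at these places and positive at the others. Extend $f$ to a form $q$ on $V_0\oplus Ke$ by $e\perp V_0$ and $q(e,e)=d$, and put $L=L_0\oplus\OK e$. The group $O(L)$ contains the reflection $\iota$ in $e$. It also contains $\Gamma$, acting trivially on $e$.

At the place $\tau_j$, let $e_j=e/\sqrt{-\tau_j(d)}$, and let $H_j$ be a sheet of the hyperboloid $f^{\tau_j}=-1$, with $H_1=\HH^n$. As in Example \ref{ex:sqrt2}, the map $x\mapsto[e_j+ix]$ embeds $H_j$ in a bounded symmetric domain $\Dom_j$ of complex dimension $n$. Put $H=\prod H_j$ and $\Dom=\prod\Dom_j$. The involution $\sigma:[v]\mapsto[\iota\bar v]$ of $\Dom$ is antiholomorphic and fixes $H$. By (A2), the group $\Gamma$ preserves $H$. It therefore acts holomorphically on $\Dom$, commuting with $\sigma$.

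Let $\Lambda$ be a torsion-free normal subgroup of finite index in $O(L)$ that lies in the identity component of the orthogonal group at every place. By Baily and Borel, \cite[\S10]{BB}, $S=\Lambda\backslash\Dom$ is a smooth quasi-projective variety. The underlying $\Q$-group is almost $\Q$-simple of dimension greater than three. So the boundary of $S$ in its normal projective compactification has codimension at least two, and every meromorphic function on $S$ is rational.

It follows that $\sigma$ and the finite group $\Phi=\Gamma/(\Gamma\cap\Lambda)$ act on $S$ by semialgebraic diffeomorphisms. The fixed set of $\sigma$ is a Nash manifold of dimension $nr$. The image of $H$ is one of its components, $\Sigma$, and $H\to\Sigma$ is a covering.

If $v$ is a local holomorphic lift of the first coordinate of $\Dom$, then $q^{\tau_1}(dv,dv)$ spans a line that does not depend on the lift. These lines descend to a $\Phi$-invariant holomorphic line subbundle $\mathcal N\subset\operatorname{Sym}^2\Omega^1_S$. In a rational coframe, the ratios of the coefficients of a generator of $\mathcal N$ are meromorphic functions on $S$. So $\mathcal N$ is algebraic. On $H$ it is spanned by the hyperbolic metric of the factor $H_1$.

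Since the $H_j$ are contractible, there is a smooth $\Gamma$-equivariant map $\HH^n\to H$ whose first component is the identity. It descends to a $\Phi$-equivariant map
\[
F_0:M'=\HH^n/(\Gamma\cap\Lambda)\longrightarrow\Sigma .
\]
Give $M$ a Nash structure, \cite{Nash52}, and give its finite cover $M'$ the induced one. Embed $\Sigma$ equivariantly, as a Nash submanifold, in an orthogonal representation of $\Phi$. Approximate $F_0$ in the $C^1$ topology by a polynomial map, average over $\Phi$, and compose with the nearest point projection to $\Sigma$. This projection is Nash and equivariant near the compact set $F_0(M')$. The result is an equivariant Nash map $F:M'\to\Sigma$, as $C^1$-close to $F_0$ as we wish.

The map $F$ lifts to a $\Gamma$-equivariant map $\HH^n\to H$ close to the original one. Its first component descends to a map $\psi:M\to M$ that is $C^1$-close to the identity, and is therefore a diffeomorphism. The line $F^*\mathcal N$ descends to a semialgebraic family of lines on $M$, spanned by $\psi^*g_{\mathrm{hyp}}$. Its unique section of trace one, relative to a fixed Nash metric on $M$, is a Nash metric conformal to $\psi^*g_{\mathrm{hyp}}$. Lemma \ref{lem:embed} completes the proof.
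\end{proof}

Collecting the results of this section, we arrive at the classification.

\begin{theorem}\label{thm:main}
An aspherical Kleinian manifold of dimension $n\geq3$ is algebraic if and only if it is conformally equivalent to a flat manifold, or to a hyperbolic manifold $\HH^n/\Gamma$ with $\Gamma$ admissible.
\end{theorem}

\begin{proof}
Necessity follows from the discussion of elementary groups in Section \ref{sec:real}, Lemma \ref{lem:fuchsian} and Theorem \ref{thm:necessary}. In the hyperbolic case, sufficiency is Theorem \ref{thm:sufficient}.

By Bieberbach's theorem, a closed flat manifold is the quotient of a flat torus by a finite group of affine isometries acting freely. On $(S^1)^n\subset\R^{2n}$ such maps are polynomial, and the flat metric is Nash. Generators of the ring of invariant polynomials realize the quotient as a Nash manifold, to which the metric descends. So Lemma \ref{lem:embed} applies.
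\end{proof}

On a surface, every conformal structure is algebraic. Mostow rigidity now gives the opposite behavior in higher dimensions.

\begin{corollary}\label{cor:unique}
Two homotopy equivalent algebraic aspherical Kleinian manifolds of dimension $n\geq3$ are either both conformal to flat manifolds or conformally equivalent to each other.
\end{corollary}

\section{Examples}\label{sec:examples}

Examples \ref{ex:sqrt2} and \ref{ex:weeks} show that arithmetic manifolds occur on both sides of Theorem \ref{thm:main}. We close with three further families.

\subsection{A non-arithmetic reflection group}

\begin{example}
Consider the compact Coxeter tetrahedron in $\HH^3$ whose diagram is a cycle with labels $3,4,3,5$. Its reflection group is not arithmetic, \cite{Vinberg67}. Scale the normal vectors $v_i$ of the faces so that $f(v_i,v_i)=2$. The other scalar products are the numbers $-2\cos(\pi/m_{ij})$, which are integers of $K=\Q(\sqrt2,\sqrt5)$. The reflections $x\mapsto x-f(x,v_i)v_i$ preserve the lattice $\sum\OK v_i$, so (A1) holds.

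Any three of the reflections generate a finite group that acts absolutely irreducibly on the span of their normals. So every conjugate form $f^\tau$ is positive definite on such a span. Being nondegenerate, it has signature $(4,0)$ or $(3,1)$. Reflections in spacelike vectors preserve the timelike cones, so (A2) holds as well. Every torsion-free subgroup of finite index therefore gives an algebraic, non-arithmetic hyperbolic $3$-manifold.
\end{example}

\subsection{Manifolds with short geodesics}

\begin{example}
In every dimension, Belolipetsky and Thomson constructed closed hyperbolic manifolds with arbitrarily short closed geodesics, \cite{BT}. They are quasi-arithmetic, and they are non-arithmetic once the geodesic is short enough, \cite{Thomson}. A quasi-arithmetic lattice whose adjoint traces are all algebraic integers is arithmetic, \cite{Vinberg71}. So these lattices contain elements with a non-integral eigenvalue, which violates (A1).

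Together with Example \ref{ex:sqrt2}, this shows that for every $n\geq3$ there are both algebraic and non-algebraic closed hyperbolic $n$-manifolds.
\end{example}

\subsection{Bending}

\begin{example}
Let $M=\HH^n/\Gamma$ contain an embedded two-sided totally geodesic hypersurface, as suitable finite covers of the manifolds in Example \ref{ex:sqrt2} do. Bending along the hypersurface gives a family $M_t$ of flat conformal structures on $M$, whose holonomy is not Fuchsian for small $t\neq0$, \cite{JM}. For small $t$ these structures are quasi-Fuchsian, \cite{Sullivan}, and so they are aspherical Kleinian manifolds. By Lemma \ref{lem:fuchsian}, $M_t$ is not algebraic for any small $t\neq0$. This is so even when $M_0$ is algebraic and the holonomy of $M_t$ is defined over a number field.
\end{example}

\begin{remark}
Asphericity was used in Lemma \ref{lem:dominant} to find a point where the map $u$ has rank $n$. For manifolds whose holonomy has small cohomological dimension, such as Schottky manifolds, there need not be such a point. Our theorem does not decide which of those are algebraic.
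\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{ACT} D. Allcock, J. Carlson and D. Toledo, Hyperbolic geometry and moduli of real cubic surfaces, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 43 (2010).

\bibitem{BFMS} U. Bader, D. Fisher, N. Miller and M. Stover, Arithmeticity, superrigidity and totally geodesic submanifolds of complex hyperbolic manifolds, \emph{Invent. Math.} 233 (2023); arXiv:2006.03008.

\bibitem{BEG} T. N. Bailey, M. G. Eastwood and A. R. Gover, Thomas's structure bundle for conformal, projective and related structures, \emph{Rocky Mountain J. Math.} 24 (1994).

\bibitem{BB} W. L. Baily and A. Borel, Compactification of arithmetic quotients of bounded symmetric domains, \emph{Ann. of Math.} 84 (1966).

\bibitem{BT} M. Belolipetsky and S. Thomson, Systoles of hyperbolic manifolds, \emph{Algebr. Geom. Topol.} 11 (2011).

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

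\bibitem{CV} E. Calabi and E. Vesentini, On compact, locally symmetric K\"ahler manifolds, \emph{Ann. of Math.} 71 (1960).

\bibitem{CT} J. Carlson and D. Toledo, Harmonic mappings of K\"ahler manifolds to locally symmetric spaces, \emph{Publ. Math. IH\'ES} 69 (1989).

\bibitem{CG} S. S. Chen and L. Greenberg, Hyperbolic spaces, in \emph{Contributions to Analysis}, Academic Press, 1974.

\bibitem{Corlette} K. Corlette, Flat $G$-bundles with canonical metrics, \emph{J. Differential Geom.} 28 (1988).

\bibitem{EG} H. Esnault and M. Groechenig, Cohomologically rigid local systems and integrality, \emph{Selecta Math.} 24 (2018).

\bibitem{Garsia61} A. M. Garsia, An imbedding of closed Riemann surfaces in Euclidean space, \emph{Comment. Math. Helv.} 35 (1961).

\bibitem{Garsia62} A. M. Garsia, On the conformal types of algebraic surfaces of Euclidean space, \emph{Comment. Math. Helv.} 37 (1962/63).

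\bibitem{Gromov} M. Gromov, Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems, \emph{Bull. Amer. Math. Soc.} 54 (2017).

\bibitem{JM} D. Johnson and J. Millson, Deformation spaces associated to compact hyperbolic manifolds, in \emph{Discrete Groups in Geometry and Analysis}, Birkh\"auser, 1987.

\bibitem{JZ} J. Jost and K. Zuo, Harmonic maps of infinite energy and rigidity results for Archimedean and non-Archimedean representations of fundamental groups of quasiprojective varieties, \emph{J. Differential Geom.} 47 (1997).

\bibitem{KP} C. Klevdal and S. Patrikis, $G$-cohomologically rigid local systems are integral, \emph{Trans. Amer. Math. Soc.} 375 (2022); arXiv:2009.07350.

\bibitem{MR} C. Maclachlan and A. W. Reid, \emph{The Arithmetic of Hyperbolic 3-Manifolds}, Springer, 2003.

\bibitem{Moc06} T. Mochizuki, \emph{Kobayashi--Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque 309 (2006); arXiv:math/0411300.

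\bibitem{Moc07} T. Mochizuki, \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules}, Mem. Amer. Math. Soc. 185 (2007); see also arXiv:math/0402122, Theorem 1.1.

\bibitem{Nash52} J. Nash, Real algebraic manifolds, \emph{Ann. of Math.} 56 (1952).

\bibitem{Nash54} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954).

\bibitem{Nash56} J. Nash, The imbedding problem for Riemannian manifolds, \emph{Ann. of Math.} 63 (1956).

\bibitem{Saito} M. Saito, Mixed Hodge modules, \emph{Publ. Res. Inst. Math. Sci.} 26 (1990).

\bibitem{Sampson} J. H. Sampson, Applications of harmonic maps to K\"ahler geometry, \emph{Contemp. Math.} 49 (1986).

\bibitem{Schmudgen} K. Schm\"udgen, The $K$-moment problem for compact semi-algebraic sets, \emph{Math. Ann.} 289 (1991).

\bibitem{Shimura} G. Shimura, On the real points of an arithmetic quotient of a bounded symmetric domain, \emph{Math. Ann.} 215 (1975).

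\bibitem{Simpson90} C. Simpson, Harmonic bundles on noncompact curves, \emph{J. Amer. Math. Soc.} 3 (1990).

\bibitem{Simpson92} C. Simpson, Higgs bundles and local systems, \emph{Publ. Math. IH\'ES} 75 (1992).

\bibitem{Sullivan} D. Sullivan, Quasiconformal homeomorphisms and dynamics II, \emph{Acta Math.} 155 (1985).

\bibitem{Thomson} S. Thomson, Quasi-arithmeticity of lattices in $PO(n,1)$, \emph{Geom. Dedicata} 180 (2016).

\bibitem{Vinberg67} E. B. Vinberg, Discrete groups generated by reflections in Loba\v{c}evski\u{\i} spaces, \emph{Mat. Sb.} 72 (1967).

\bibitem{Vinberg71} E. B. Vinberg, Rings of definition of dense subgroups of semisimple linear groups, \emph{Math. USSR Izv.} 5 (1971).

\bibitem{Weil} A. Weil, Remarks on the cohomology of groups, \emph{Ann. of Math.} 80 (1964).

\bibitem{Zuo} K. Zuo, Factorizations of nonrigid Zariski dense representations of $\pi_1$ of projective algebraic manifolds, \emph{Invent. Math.} 118 (1994).

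\end{thebibliography}

\end{document}
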